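\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\GT}{\mathbb{GT}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}

\title{The two-time problem in the bulk of Warren's interlacing Brownian motions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider time-like correlations in Warren's process, the $2+1$ dimensional growth model whose edge is Brownian last-passage percolation. We prove that the bulk fluctuations at all levels and times converge to a single Gaussian free field, frozen along the characteristics, and that the dynamic exponent equals $2$.
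\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the two-time problem inside a growing random surface whose boundary is a last-passage percolation model. For the last-passage times the problem was solved by Johansson, for Brownian weights in \cite{Jo1} and for geometric weights in \cite{Jo2}. The second solution starts from a transition function modelled on work of Warren \cite{Wa}. In Warren's construction the last-passage time is only the extreme particle of a two-dimensional array. We ask how the rest of the array is correlated in the time-like direction.

Let $(B^n_j)_{1\le j\le n}$ be independent standard Brownian motions, with filtration $(\cF_t)$. Put $X^1_1=B^1_1$. Recursively, let $X^n_j$ be $B^n_j$, started at the origin and reflected so as to stay between $X^{n-1}_{j-1}$ and $X^{n-1}_j$, where $X^{n-1}_0=-\infty$ and $X^{n-1}_n=\infty$. Thus
\begin{equation}\label{sde}
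dX^n_j=dB^n_j+dL^{n,+}_j-dL^{n,-}_j,
\end{equation}
where $L^{n,+}_j$ increases only when $X^n_j=X^{n-1}_{j-1}$, and $L^{n,-}_j$ only when $X^n_j=X^{n-1}_j$. The rightmost particle on level $n$ is the Brownian last-passage time,
\[
X^n_n(t)=\max_{0=t_0\le\dots\le t_n=t}\ \sum_{k=1}^n\big(B^k_k(t_k)-B^k_k(t_{k-1})\big).
\]
Warren \cite{Wa} proved that each level $X^n$ is a Dyson Brownian motion, so its particles are distinct at positive times. He also proved that the array $X(t)$ has the law of the eigenvalues of the top left corners of a GUE matrix whose entries have variance $t$. The height function
\begin{equation}\label{height}
h(x,n,t)=\#\{j:X^n_j(t)>x\}
\end{equation}
is a random surface over the $(x,n)$-plane which evolves by a local rule. It is a diffusive limit, \cite{GoSh}, of the growth model of Borodin and Ferrari \cite{BoFe}, the basic solvable example in the anisotropic KPZ class.

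Two pairs $(n,t)$ and $(N,T)$ with $t<T$ are space-like if $n\ge N$, and time-like if $n<N$. Along space-like paths the correlations are determinantal, see \cite{FeFr}. Borodin and Ferrari used such formulas for their model to prove convergence to the Gaussian free field along space-like paths. They conjectured, \cite[Conjecture 1.4]{BoFe}, that the same field also governs time-like points. This would mean that the fluctuations are carried unchanged along the rays from the origin, which are the characteristics. A finer prediction is due to Wolf \cite{Wo}. An anisotropic surface should have the exponents of the Edwards--Wilkinson equation, so that a structure of size $\ell$ survives for a time $\ell^2$. At the edge the corresponding time is $\ell^{3/2}$.

We prove both statements for Warren's process. Theorem \ref{ThGFF} gives the joint limit law of the linear statistics at arbitrary levels and times. Theorem \ref{ThExp} gives matching upper and lower bounds, on all mesoscopic scales, for the amount by which the surface changes along a characteristic.

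At the edge, \cite{Jo2} has been extended to several times in \cite{JoRa} and \cite{Liu}, and the full limit is the directed landscape \cite{DOV}. Much less is known in the bulk. Logarithmic upper bounds on the growth of the height variance in stationary versions of the Borodin--Ferrari model were obtained in \cite{To} and \cite{CFT}. Slow decorrelation and convergence to the Edwards--Wilkinson equation were proved in \cite{BCT} and \cite{BCF}, but only after a limit in which the dynamics becomes linear and Gaussian. For a regularized continuum anisotropic KPZ equation, Cannizzaro, Erhard and Toninelli \cite{CET} proved that the diffusivity grows logarithmically, using the Gaussian invariant measure. To our knowledge, neither the time-like limit nor the dynamic exponent has been determined before for an interlacing particle model.

No time-like determinantal formula is known in the bulk, and we do not use one. Instead we replace the local times in (\ref{sde}) by explicit functions of characteristic polynomials. This is a Boltzmann--Gibbs principle in the sense of \cite{BrRo}, and the error is controlled by an inequality of the type introduced by Kipnis and Varadhan \cite{KiVa}. The new ingredient is an exact representation of the error as the divergence of a vector field built from eigenvectors of GUE corners. Eigenvectors of corners that are $d$ levels apart have squared overlaps of order at most $1/d$, and $\sum 1/d$ diverges only logarithmically. This is the source of the exponent $2$.

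The results are stated in section \ref{secresults}. In section \ref{secmain} they are deduced from five lemmas, which are proved in sections \ref{seclemmas} and \ref{secasym}. Section \ref{secrelation} compares the answer with the matrix dynamics and with the edge.

\bigskip
\noindent
{\bf Notation} We write $Z^\circ=Z-\E Z$ and $\|Z\|=(\E|Z|^2)^{1/2}$. For deterministic $a>0$, both $Z\prec a$ and $Z=O_\prec(a)$ mean that $(\E|Z|^p)^{1/p}\le C_{p,\epsilon}N^\epsilon a$ for all $p\ge1$ and $\epsilon>0$, uniformly in the other parameters. An event has overwhelming probability if its complement has probability $O(N^{-p})$ for every $p$. For a variable which is $O_\prec(N^C)$ it is enough to prove a bound $\prec$ on such events. Constants may depend on the number $\kappa$ in Theorem \ref{ThExp}.

\section{Results}\label{secresults}

At time $t$, level $n$ fills the interval $[-2\sqrt{nt},2\sqrt{nt}]$. Let $T_k$ be the Chebyshev polynomials of the first kind, and define
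\begin{equation}\label{xi}
\xi_k(n,t)=\Big(\sum_{j=1}^nT_k\Big(\frac{X^n_j(t)}{2\sqrt{nt}}\Big)\Big)^\circ,\qquad k\ge1.
\end{equation}

\begin{theorem}\label{ThGFF}
Let $\nu_p,t_p>0$ and $k_p\ge1$, $1\le p\le P$, be arbitrary, and put $r_p=\nu_p/t_p$. As $L\to\infty$, the variables $\xi_{k_p}([\nu_pL],t_pL)$ converge jointly in distribution to a centered Gaussian vector with covariances
\begin{equation}\label{cov}
\delta_{k_p,k_{p'}}\,\frac{k_p}4\left(\frac{\min(r_p,r_{p'})}{\max(r_p,r_{p'})}\right)^{k_p/2}.
\end{equation}
\end{theorem}

The limit depends on $(n,t)$ only through $n/t$. Up to normalization, (\ref{cov}) is the covariance of the Fourier coefficients of a Gaussian free field in the upper half-plane along the semicircles of radii $\sqrt{r_p}$, see \cite{Bo1}. So the entire space-time field is the pull-back of one free field under the map
\[
(x,n,t)\mapsto\frac{x+\mathrm{i}\sqrt{4nt-x^2}}{2t},
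\]
which is constant on rays.

To look at smaller scales, we define for $\im\zeta>0$
\begin{equation}\label{smoothed}
\cH_\zeta(n,t)=\frac1\pi\sum_{j=1}^n\arg\Big(\zeta-\frac{X^n_j(t)}t\Big).
\end{equation}
This is the height (\ref{height}) at $x=t\re\zeta$, averaged in $x$ with the Cauchy kernel of width $t\im\zeta$. When $n$ and $t$ are of the same order, the spacing between particles in the bulk is of order $1$.

\begin{theorem}\label{ThExp}
Fix $\kappa\in(0,1)$ and $\epsilon>0$. Assume that $r=N/T\in[\kappa,1/\kappa]$ and $\kappa T\le t<T$, and that
\[
|\re\zeta|\le(2-\kappa)\sqrt r,\qquad N^{\kappa-1}\le\im\zeta\le1.
\]
Put $\ell=N\im\zeta$ and $\tau=T-t$. If $1\le\tau\le\ell^2$, $|n-rt|\le\sqrt\tau$ and $N\ge N_0(\kappa,\epsilon)$, then
\begin{equation}\label{main}
N^{-\epsilon}\frac{\sqrt\tau}\ell\le\E\Var\big(\cH_\zeta(N,T)\,\big|\,\cF_t\big)\le\Var\big(\cH_\zeta(N,T)-\cH_\zeta(n,t)\big)\le N^\epsilon\frac{\sqrt\tau}\ell.
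\end{equation}
\end{theorem}

By the upper bound, the surface on scale $\ell$ is frozen along the characteristic as long as $\tau\le\ell^{2-\epsilon}$. By the lower bound, no function of the past predicts it essentially better, and at time $\tau=\ell^2$ the unpredictable part has variance at least $N^{-\epsilon}$. In this sense the dynamic exponent is $2$.

\begin{remark}
{\rm The conjecture in \cite{BoFe} is formulated for the model with Poisson jumps, and for moments of the height at single points. We prove its analogue for the Brownian model and for smoothed heights, and we do not treat the discrete models. Also, the factors $N^{\pm\epsilon}$ hide the logarithmic correction that one expects from \cite{CET}.}
\end{remark}

\section{Proof of the main theorems}\label{secmain}

We fix the parameters as in Theorem \ref{ThExp}, and from now on use $n$ as a running level index. Only the levels up to $2N$ are needed. Let $\GT$ be the closed convex cone of interlacing arrays $x=(x^1,\dots,x^{2N})$. Call a function on $\GT$ \emph{admissible} if it is locally Lipschitz and its gradient has at most polynomial growth.

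Let $s\in[t,T]$ and $z=s\zeta$, so that $\im z$ is of order $\ell$. Put
\[
f(y)=\frac1{y-z},\qquad p_n(y)=\prod_{j=1}^n(y-x^n_j),\qquad m_n=-\sum_{j=1}^nf(x^n_j),\qquad m_n'=\sum_{j=1}^nf'(x^n_j),
\]
and
\[
\Lambda_n=\sum_{j=1}^n\log\Big(\zeta-\frac{x^n_j}s\Big),\qquad Y_n=\frac{p_n(z)}{s\,p_{n-1}(z)}.
\]
Then $\im\Lambda_n=\pi\cH_\zeta$, and $\log Y_n=\Lambda_n-\Lambda_{n-1}$ by interlacing. These are functions of $(s,x)$, and we write $\Lambda_n(s)$ for the value at $x=X(s)$. It\^o's formula gives
\begin{equation}\label{ito}
d\Lambda_n=\sum_jf(X^n_j)\,dB^n_j+dJ_n+\Big(\frac12m_n'+\zeta m_n-\frac ns\Big)ds,
\end{equation}
where
\[
dJ_n=\sum_jf(X^n_j)\big(dL^{n,+}_j-dL^{n,-}_j\big).
\]
The difficulty is to understand $J_n$. Let $Z^{n,+}_j=x^n_j-x^{n-1}_{j-1}$ and $Z^{n,-}_j=x^{n-1}_j-x^n_j$. For continuous $u$ of polynomial growth, define
\[
\nu^{n,\pm}_j(u)=\lim_{\epsilon\downarrow0}\frac1\epsilon\,\E\big[u(X(s));\,Z^{n,\pm}_j<\epsilon\big],\qquad
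\cB_n(u)=\sum_j\big(\nu^{n,+}_j-\nu^{n,-}_j\big)\big(f(x^n_j)u\big).
\]
Thus $\nu^{n,\pm}_j$ is the density of $X(s)$ on the face $Z^{n,\pm}_j=0$ of $\GT$. The first two lemmas are routine.

\begin{lemma}\label{LemLocal}
If $u_s(x)$ is continuous in $(s,x)$ and has polynomial growth, then for $t\le s_1<s_2\le T$,
\[
\E\int_{s_1}^{s_2}u_s(X(s))\,dL^{n,\pm}_j=\int_{s_1}^{s_2}\nu^{n,\pm}_j(u_s)\,ds.
\]
\end{lemma}

\begin{lemma}\label{LemFlow}
Let $F(x)$ and $G_s(x)$ be smooth, and admissible uniformly in $s$. There is a function $w_s(x)$, continuous in $(s,x)$ and admissible uniformly in $s$, such that
\[
F(X(T))+\int_s^TG_{s'}(X(s'))\,ds'=w_s(X(s))+\int_s^T\nabla w_{s'}(X(s'))\cdot dB,\qquad t\le s\le T.
\]
\end{lemma}

Next, we work at a fixed time $s$. We realize $X(s)$ as the spectra of the corners $A_n$ of a GUE matrix $A$ with entries of variance $s$. Let $u^n_j\in\mathbb C^n\subset\mathbb C^{2N}$ be unit eigenvectors of $A_n$. For a given $n$ we abbreviate $x_i=x^{n-1}_i$, $f_i=f(x_i)$, $m=m_{n-1}$, $m'=m'_{n-1}$ and $Y=Y_n$. By the Schur complement formula,
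\begin{equation}\label{schur}
\frac{p_n(y)}{p_{n-1}(y)}=y-A_{nn}-s\sum_{i=1}^{n-1}\frac{g_i}{y-x_i},\qquad
g_i=\frac{|\langle u^{n-1}_i,Ae_n\rangle|^2}s=-\frac{p_n(x_i)}{s\,p'_{n-1}(x_i)}.
\end{equation}
Given $A_{n-1}$, the $g_i$ are independent standard exponential variables, independent of the $N(0,s)$ variable $A_{nn}$. Note that $g_i=0$ when $x_i$ touches a particle on level $n$. Differentiating (\ref{schur}) at $y=z$ gives
\begin{equation}\label{S}
S:=\sum_ig_if_i^2=Y(m_n-m)-\frac1s.
\end{equation}

Let $\bar m$ be the root of $\bar m(\zeta-\bar m)=n/s$ in the lower half-plane, and put
\[
q=\zeta-\bar m,\qquad\theta=\frac{3q-Y}{2q}.
\]
The numbers $\bar m$ and $q$ are the typical values of $m$ and $Y$, so $\theta$ is close to $1$. Define
\begin{equation}\label{K}
K_n=\frac12m'-\frac12m^2-\theta\Big(mY-\frac{n-1}s\Big)-\frac{YS}{2q}.
\end{equation}
By (\ref{S}), $K_n$ is a smooth admissible function on $\GT$. Finally, let $V^{(n)}$ be the random vector whose component at particle $j$ of level $k$ is
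\begin{equation}\label{V}
V^{(n)}_{k,j}=\sum_{i=1}^{n-1}|\langle u^{n-1}_i,u^k_j\rangle|^2\,v_i,\qquad v_i=f_i(1-\theta g_i),
\end{equation}
for $k\le n-1$, and is zero for $k\ge n$. The following identity is the key to the proof.

\begin{lemma}\label{LemIBP}
For every admissible $u$ and $1\le n\le2N$,
\[
\cB_n(u)=\E[K_nu]+\E[V^{(n)}\cdot\nabla u],
\]
where $K_n$, $u$ and $\nabla u$ are evaluated at $X(s)$.
\end{lemma}

We will use it to replace $dJ_n$ by $K_n\,ds$. After this replacement the drift in (\ref{ito}) equals $-\frac ns(\Lambda_n-\Lambda_{n-1})+R_n$, where
\begin{equation}\label{R}
R_n=\frac12m_n'+\zeta m_n-\frac ns+K_n+\frac ns\log Y_n.
\end{equation}
The next two lemmas show that the replacement is cheap and that $R_n$ is almost deterministic. In both, $(c_n)$ is a deterministic sequence supported in
\[
\cN_s=\{n:|n-rs|\le N^{2/3}\},
\]
and $|c|_1$, $|c|_2$ are its $\ell^1$ and $\ell^2$ norms.

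\begin{lemma}\label{LemV}
We have $\big\|\sum_nc_nV^{(n)}\big\|\prec\ell^{-1/2}|c|_2+\ell^{-1}|c|_1$.
\end{lemma}

\begin{lemma}\label{LemLin}
We have
\begin{align}
\Big\|\sum_nc_nR_n^\circ\Big\|&\prec\ell^{-3/2}|c|_2+\ell^{-2}|c|_1,\label{Rbound}\\
\Big\|\sum_nc_nK_n^\circ\Big\|+\Big\|\sum_nc_n(\log Y_n)^\circ\Big\|&\prec\ell^{-1/2}|c|_2+\ell^{-1}|c|_1.\label{Kbound}
\end{align}
Furthermore, there is a constant $c_0>0$ such that for $n\in\cN_s$,
\begin{equation}\label{fbounds}
(m_n')^\circ\prec\ell^{-2},\qquad\sum_j|f(x^n_j)|^2\prec\ell^{-1},\qquad\E\sum_j\big(\im f(x^n_j)\big)^2\ge c_0\ell^{-1}.
\end{equation}
\end{lemma}

The linear equation $\partial_s\Lambda_n=-\frac ns(\Lambda_n-\Lambda_{n-1})$ is solved by binomial averaging. Let
\[
\phi_n(s)=\binom Nn\Big(\frac sT\Big)^n\Big(1-\frac sT\Big)^{N-n},\qquad0\le n\le N.
\]
Then $\phi_n(T)=\delta_{n,N}$ and $s\,\partial_s\phi_n=n\phi_n-(n+1)\phi_{n+1}$. The distribution $\phi(s)$ has mean $rs$ and variance of order $T-s$, and
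\begin{equation}\label{phi2}
\sum_n\phi_n(s)^2\le\max_n\phi_n(s)\le C(T-s)^{-1/2}.
\end{equation}
It gives mass at most $2\exp(-2N^{1/3})$ to the complement of $\cN_s$. Since $\Lambda_n$, $R_n$ and $V^{(n)}$ are $O_\prec(N^C)$ for all $n$, the levels outside $\cN_s$ can be ignored in sums weighted by $\phi$.

\begin{proposition}\label{PropMain}
Uniformly for $s\in[t,T]$,
\[
\Big\|\Big(\Lambda_N(T)-\sum_n\phi_n(s)\Lambda_n(s)\Big)^\circ\Big\|^2\prec\frac{\sqrt\tau}\ell.
\]
\end{proposition}

\begin{proof}
We have $\sum_n(\partial_s\phi_n)\Lambda_n=\sum_n\phi_n\frac ns\log Y_n$. Hence (\ref{ito}) and (\ref{R}) give
\begin{equation}\label{decomp}
\Lambda_N(T)-\sum_n\phi_n(s)\Lambda_n(s)=M_s+I_s+\int_s^T\sum_n\phi_nR_n\,ds',
\end{equation}
where
\[
M_s=\int_s^T\sum_{n,j}\phi_nf(X^n_j)\,dB^n_j,\qquad I_s=\int_s^T\sum_n\phi_n\,(dJ_n-K_n\,ds').
\]
By (\ref{fbounds}) and (\ref{phi2}),
\begin{equation}\label{Mbound}
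\|M_s\|^2\prec\sqrt\tau/\ell.
\end{equation}
By (\ref{Rbound}) and (\ref{phi2}), the last term of (\ref{decomp}), once centered, has norm $\prec\tau^{3/4}\ell^{-3/2}+\tau\ell^{-2}$. This is enough, since $\sqrt\tau\le\ell$.

It remains to bound $I_s$, which has all moments by (\ref{decomp}). Apply Lemma \ref{LemFlow} with $F=\Lambda_N(T,\cdot)$ and $G=-\sum_n\phi_nR_n$, and put $U_s=w_s-\sum_n\phi_n(s)\Lambda_n$. Then (\ref{decomp}) becomes
\[
I_s=U_s(X(s))+\int_s^T\nabla U_{s'}\cdot dB.
\]
Therefore
\begin{equation}\label{energy}
\E[I_s\,|\,\cF_s]=U_s(X(s)),\qquad\int_s^T\|\nabla U_{s'}\|^2\,ds'\le\|I_s\|^2.
\end{equation}
The process $I$ is continuous and of finite variation, with $I_T=0$, so
\[
|I_s|^2=2\re\int_s^T\overline{I_{s'}}\,\sum_n\phi_n\,(dJ_n-K_n\,ds').
\]
Under the expectation we may replace $I_{s'}$ by its optional projection $U_{s'}(X(s'))$. The integrability needed for this follows from Lemma \ref{LemLocal}, because $\E[|I_{s'}|\,|\,\cF_{s'}]$ is bounded by a polynomial in $|X(s')|$. Write $V=\sum_n\phi_nV^{(n)}$. Lemmas \ref{LemLocal} and \ref{LemIBP}, together with (\ref{energy}), give
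\[
\|I_s\|^2=2\re\int_s^T\E\big[V\cdot\nabla\overline{U_{s'}}\,\big]\,ds'\le2\Big(\int_s^T\|V\|^2\,ds'\Big)^{1/2}\|I_s\|.
\]
By Lemma \ref{LemV} and (\ref{phi2}), we conclude that
\[
\|I_s\|^2\le4\int_s^T\|V\|^2\,ds'\prec\frac{\sqrt\tau}\ell+\frac\tau{\ell^2}\le\frac{2\sqrt\tau}\ell.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThExp}]
Let $n_0$ denote the earlier level in (\ref{main}). By (\ref{Kbound}), for $n\in\cN_t$,
\[
\|(\Lambda_n(t)-\Lambda_{n_0}(t))^\circ\|\prec\Big(\frac{|n-n_0|}\ell\Big)^{1/2}+\frac{|n-n_0|}\ell.
\]
Since $\sum_n\phi_n(t)|n-n_0|\le C\sqrt\tau$, the upper bound follows from Proposition \ref{PropMain}. The middle inequality holds because $\cH_\zeta(n_0,t)$ is $\cF_t$-measurable.

We turn to the lower bound. Let $u_s$ be the function given by Lemma \ref{LemFlow} for $F=\im\Lambda_N(T,\cdot)$ and $G=0$. Then
\begin{equation}\label{sigma}
\sigma^2:=\E\Var\big(\im\Lambda_N(T)\,|\,\cF_t\big)=\int_t^T\|\nabla u_s\|^2\,ds.
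\end{equation}
Write $u_s=\sum_n\phi_n(s)\im\Lambda_n+\hat U_s+\text{const}$, where $\E\hat U_s(X(s))=0$. By Proposition \ref{PropMain}, (\ref{Mbound}) and the upper bound just proved,
\begin{equation}\label{Uhat}
\|\hat U_s\|^2\prec\frac{\sqrt\tau}\ell,\qquad\int_t^T\|\nabla\hat U_s\|^2\,ds\prec\frac{\sqrt\tau}\ell.
\end{equation}

We may assume that $\epsilon<\min(\kappa,1/10)$. Put $W=N^\epsilon\sqrt\tau$, and suppose first that $W\le\ell$. Let $\psi_n=\chi((n-rs)/W)$, where $\chi$ is Lipschitz with $1_{[-1,1]}\le\chi\le1_{[-2,2]}$. We test $\nabla u_s$ against the vector field $\Phi$ with components $\Phi_{n,j}=\psi_n\im f(x^n_j)$. By (\ref{fbounds}) and Chebyshev's inequality,
\begin{equation}\label{signal}
\|\Phi\|^2\prec\frac W\ell,\qquad
\E\Big[\Phi\cdot\nabla\sum_n\phi_n\im\Lambda_n\Big]=\sum_n\phi_n\psi_n\,\E\sum_j\big(\im f(x^n_j)\big)^2\ge\frac{c_0}{2\ell}.
\end{equation}

The density of $X(s)$ on $\GT$ depends only on level $2N$, where $\Phi$ vanishes. Put $c_n=\psi_n-\psi_{n-1}$. The divergence theorem, followed by Lemma \ref{LemIBP}, gives
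\begin{align*}
\E[\Phi\cdot\nabla\hat U_s]&=-\im\Big(\sum_nc_n\cB_n(\hat U_s)+\E\Big[\hat U_s\sum_n\psi_nm_n'\Big]\Big)\\
&=-\im\Big(\E\Big[\hat U_s\sum_n\big(c_nK_n+\psi_nm_n'\big)^\circ\Big]+\E\Big[\sum_nc_nV^{(n)}\cdot\nabla\hat U_s\Big]\Big).
\end{align*}
Here $|c|_1\le C$, $|c|_2^2\le C/W$ and $W\le\ell$. By Lemmas \ref{LemV} and \ref{LemLin}, both sums in the last line have norm $\prec(W\ell)^{-1/2}$. Using (\ref{Uhat}) and $\tau\ge1$, we obtain
\[
\int_t^T\big|\E[\Phi\cdot\nabla\hat U_s]\big|\,ds\prec\frac\tau\ell\Big(\frac{\sqrt\tau}W\Big)^{1/2}=N^{-\epsilon/2}\frac\tau\ell.
\]
Combining this with (\ref{sigma}) and (\ref{signal}), we see that for large $N$,
\[
\frac{c_0\tau}{4\ell}\le\int_t^T\E[\Phi\cdot\nabla u_s]\,ds\le\sigma\Big(\int_t^T\|\Phi\|^2\,ds\Big)^{1/2}\prec\sigma\Big(\frac{\tau W}\ell\Big)^{1/2}.
\]
Hence $\sigma^2\ge N^{-2\epsilon}\sqrt\tau/\ell$.

If $W>\ell$, we apply this with $\tau$ replaced by $N^{-2\epsilon}\ell^2\in[1,\tau]$. Since $\sigma^2$ increases with $\tau$, we get $\sigma^2\ge N^{-3\epsilon}\ge N^{-3\epsilon}\sqrt\tau/\ell$. As $\epsilon$ is arbitrary, the theorem is proved.
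\end{proof}

\begin{proof}[Proof of Theorem \ref{ThGFF}]
Fix $0<t_0<\min_pt_p$ and an index $p$. Put $N=[\nu_pL]$, $T=t_pL$, $t=t_0L$ and $n=[Nt/T]$. For a real function $\varphi$, let
\[
D(\varphi)=\sum_j\varphi\big(X^N_j(T)/T\big)-\sum_j\varphi\big(X^n_j(t)/t\big).
\]
By Theorem \ref{ThExp}, $\Var D(\varphi)\to0$ if $\varphi$ is a finite linear combination of the functions $y\mapsto\arg(\zeta-y)$ with $|\re\zeta|<\sqrt{r_p}$ and $0<\im\zeta<1$. The derivatives of these functions are Poisson kernels. They span a dense subspace of $C[-2\sqrt{r_p},2\sqrt{r_p}]$, because a signed measure whose Poisson integral vanishes on an open set is zero.

The Gaussian Poincar\'e inequality gives
\[
\Var\sum_j\varphi\big(X^n_j(t)/t\big)\le\frac1t\,\E\sum_j\varphi'\big(X^n_j(t)/t\big)^2,
\]
and similarly at $(N,T)$. If $\varphi'$ is continuous and of polynomial growth, the right side converges to $r_p$ times the integral of $\varphi'^2$ against the semicircle law on this interval. By approximation, $\Var D(\varphi)\to0$ for every polynomial $\varphi$. Since $N/T$ and $n/t$ both tend to $r_p$, it follows that
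\[
\|\xi_{k_p}(N,T)-\xi_{k_p}(n,t)\|\to0.
\]

All the variables have now been moved to the single time $t_0L$, where they are statistics of the corners of one GUE matrix. By Borodin's central limit theorem \cite{Bo1}, the Chebyshev statistics of corners of sizes asymptotic to $b_pL$ are jointly Gaussian in the limit, with covariances (\ref{cov}) in which $r_p$ is replaced by $b_p$. Here $b_p=r_pt_0$, and the theorem follows.
\end{proof}

\section{Proof of Lemmas}\label{seclemmas}

\begin{proof}[Proof of Lemma \ref{LemLocal}]
We treat $L=L^{n,+}_j$ and $Z=Z^{n,+}_j$; the other sign is symmetric. Work in the filtration generated by $X^{n-1}$ and $B^n$. In it, $X^{n-1}$ is a Dyson Brownian motion driven by noise independent of $B^n$, so $d\langle Z\rangle=2\,ds$.

Let $\psi\ge0$ be a smooth function of $x^{n-1}$ with compact support in the open Weyl chamber. Let $\chi_\epsilon(y)=\int_0^y(1-y'/\epsilon)_+\,dy'$, and apply It\^o's formula to $\psi(X^{n-1})\chi_\epsilon(Z)$. For small $\epsilon$ the process $L^{n,-}_j$ does not contribute, since $Z>\epsilon$ when it increases and $\psi\ne0$. The Dyson drift is bounded on the support of $\psi$. Moreover $0\le\chi_\epsilon\le\epsilon$, and $\chi_\epsilon'(Z)\to0$ boundedly for almost every time. Hence all terms except two tend to zero in $L^2$, and we find that
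\[
\frac1\epsilon\int\psi\,1(Z<\epsilon)\,ds\to\int\psi\,dL
\]
in $L^2$, on every subinterval of $[t,T]$.

Approximating $s\mapsto u_s(X(s))$ by step functions and taking expectations, we get the lemma for $\psi u$ with $u$ bounded. Particles on level $n-1$ do not meet, and $\nu^{n,+}_j$ gives no mass to such configurations. The general case therefore follows by monotone convergence.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LemFlow}]
The process can be started from any $x\in\GT$ by applying, level by level, the Skorokhod map for a time-dependent interval \cite{BKR}. This map is defined for arbitrary continuous ordered barriers. It is monotone in the barriers and in the starting point, and it commutes with adding a constant to all of them. So two solutions with the same noise never increase their distance in the maximum norm. Comparison with the solution started from $0$ gives moment bounds that are polynomial in $|x|$. It follows that
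\[
w_s(x)=\E\Big[F(X(T))+\int_s^TG_{s'}(X(s'))\,ds'\,\Big|\,X(s)=x\Big]
\]
is continuous, and admissible uniformly in $s$.

In the interior of $\GT$ the process is a standard Brownian motion. There $w$ solves $\partial_sw+\frac12\Delta w=-G$ and is smooth. The martingale $w_s(X(s))+\int_t^sG\,ds'$ is a stochastic integral with respect to $B$. By It\^o's formula its integrand is $\nabla w$ whenever $X(s)$ is in the interior, which is the case for almost every $s$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LemIBP}]
For $n=1$ both sides vanish, so let $n\ge2$. The law of $A$ is invariant under conjugation by $U(n-1)$. Hence the eigenprojections of $A_{n-1}$ are independent of $(x^{n-1},\dots,x^{2N})$. Condition on these projections and on $x^n,\dots,x^{2N}$. Then $x^{n-1}$ has a density proportional to the Vandermonde determinant $\Delta=\Delta(x^{n-1})$ on the box $\prod_i[x^n_i,x^n_{i+1}]$. The lower levels are Lipschitz functions of $x^{n-1}$, and first order perturbation theory gives
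\[
\frac{\partial x^k_j}{\partial x_i}=|\langle u^{n-1}_i,u^k_j\rangle|^2.
\]
The law of $X(s)$ is absolutely continuous, so $u$ is almost surely differentiable there. By the chain rule, $V^{(n)}\cdot\nabla u=\sum_iv_i\,\frac{du}{dx_i}$, where $\frac d{dx_i}$ is the total derivative.

Integrate by parts in each $x_i$. At the endpoints $x_i=x^n_{i+1}$ and $x_i=x^n_i$ we have $g_i=0$, and hence $v_i=f(x_i)$. The boundary terms therefore add up to $\cB_n(u)$, and
\[
\E[V^{(n)}\cdot\nabla u]=\cB_n(u)-\E[u\operatorname{div}v],\qquad\operatorname{div}v=\frac1\Delta\sum_i\frac{\partial(v_i\Delta)}{\partial x_i}.
\]
It remains to show that $\operatorname{div}v=K_n$.

First, $(f_i-f_l)/(x_i-x_l)=-f_if_l$ and $\sum_if_i^2=-m'$. Thus
\[
\operatorname{div}(f_i)=m'-\sum_{i<l}f_if_l=\frac12m'-\frac12m^2.
\]
Second, $\Delta/p'_{n-1}(x_i)$ does not depend on $x_i$, so by (\ref{schur}),
\[
\operatorname{div}(f_ig_i)=-\frac1s\sum_i\frac{(fp_n)'(x_i)}{p_{n-1}'(x_i)}.
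\]
Write $fp_n=P+p_n(z)f$, where $P$ is a monic polynomial of degree $n-1$. Lagrange interpolation gives $\sum_iP'(x_i)/p'_{n-1}(x_i)=n-1$. Differentiating the partial fraction expansion of $1/p_{n-1}(z)$ gives $\sum_if'(x_i)/p'_{n-1}(x_i)=-m/p_{n-1}(z)$. Hence
\[
\operatorname{div}(f_ig_i)=mY-\frac{n-1}s.
\]
Third, $\partial Y/\partial x_i=-f_iY$, so $\sum_if_ig_i\,\partial\theta/\partial x_i=YS/(2q)$. Since $v_i=f_i-\theta f_ig_i$, these three formulas give (\ref{K}).
\end{proof}

\section{Asymptotic analysis}\label{secasym}

All statements in this section concern one GUE matrix whose entries have variance $s$, where $s$ is of order $N$. For $n$ of order $N$, let $\bar x^n_j$ be the $j/n$-quantile of the semicircle law on $[-2\sqrt{ns},2\sqrt{ns}]$, and put
\[
\omega_j=\Big(\frac N{\min(j,n+1-j)}\Big)^{2/3}.
\]
The spacing of the quantiles near $\bar x^n_j$ is of order $\omega_j^{1/2}$. We use the rigidity theorem of Erd\H os, Yau and Yin \cite{EYY}, which in our normalization reads
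\begin{equation}\label{rigid}
x^n_j-\bar x^n_j\prec\omega_j^{1/2}.
\end{equation}

Let $|n-rs|\le N^{2/3}+1$. Then $\re z$ lies in the bulk, at a distance of order $N$ from both edges, and $\im z\ge cN^\kappa$. By (\ref{rigid}), $|z-x^n_j|$ is comparable to $|z-\bar x^n_j|$ with overwhelming probability. Also $\sum_j\omega_j\le CN$, and $\omega_j$ is bounded in the bulk. It follows that
\begin{equation}\label{sums}
\sum_j\omega_j|f(x^n_j)|^k\prec\ell^{1-k},\qquad k\ge1.
\end{equation}
By (\ref{rigid}) and (\ref{sums}), the sum $\sum_jf(x^n_j)^k$ differs from $n$ times the corresponding semicircle integral by $O_\prec(\ell^{-k})$. Consequently, for $n\in\cN_s$,
\begin{equation}\label{locallaw}
e:=m-\bar m\prec\ell^{-1},\qquad(m')^\circ\prec\ell^{-2},\qquad(m_n')^\circ\prec\ell^{-2},
\end{equation}
and $m'=-\bar S+O_\prec(\ell^{-2})$ with a deterministic $\bar S=O(1/N)$. Rigidity also shows that the number of particles within distance $\ell$ of $\re z$ is at least $c\ell$, with overwhelming probability. This proves (\ref{fbounds}).

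We need one estimate on eigenvectors. The mean overlaps between eigenvectors of corners were studied in \cite{AtAl}. Our bound is uniform, and its proof is a variant of the Schur complement approach to delocalization in \cite{ESY}.

\begin{lemma}\label{LemOverlap}
If $n$ is of order $N$ and $1\le k\le n$, then for all $i\le n$ and $j\le k$,
\[
|\langle u^n_i,u^k_j\rangle|^2\prec\frac{\omega_i}{n-k+1}.
\]
\end{lemma}

\begin{proof}
Fix a small $\epsilon>0$, and put $d=n-k$. We may assume that $d\ge N^{2\epsilon}$, since otherwise the trivial bound $1$ is enough. Let $D=\{k+1,\dots,n\}$ and $v=u^k_j$. The vector $b=A_nv-x^k_jv$ is supported in $D$. Let $\hat A$ be the compression of $A_n$ to $v^\perp$. Given $A_k$, the vector $b$ has independent complex Gaussian entries of variance $s$, and it is independent of $\hat A$.

Put $\eta=N^{2\epsilon}\omega_i^{1/2}$ and $w=\bar x^n_i+\mathrm i\eta$. Let $G=(A_n-w)^{-1}$, and let $\hat G=(\hat A-w)^{-1}$, extended by $0$ on $v$. Let $\mathcal J$ be a set of $J=[N^\epsilon]$ consecutive indices containing $i$. By (\ref{rigid}), with overwhelming probability $|x^n_l-\bar x^n_i|\le\eta$ for all $l\in\mathcal J$, and then
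\begin{equation}\label{ImG}
\im G\ge\frac1{2\eta}\sum_{l\in\mathcal J}u^n_l(u^n_l)^*.
\end{equation}
Since $\langle v,Gv\rangle^{-1}=x^k_j-w-\langle b,\hat Gb\rangle$, this gives
\begin{equation}\label{overlap}
|\langle u^n_i,v\rangle|^2\le2\eta\,\im\langle v,Gv\rangle\le\frac{2\eta}{\langle b,(\im\hat G)b\rangle}.
\end{equation}

Up to phases, the restrictions to $D$ of the vectors $u^n_l$, $l\in\mathcal J$, form a $d\times J$ block of a Haar unitary matrix. Such a block has the law of $\Xi_D(\Xi^*\Xi)^{-1/2}$, where $\Xi$ is an $n\times J$ standard complex Gaussian matrix and $\Xi_D$ consists of its rows in $D$. We have $J\le N^{-\epsilon}d$. The standard bounds on extreme singular values of Gaussian matrices therefore show that all $J$ squared singular values of the block are at least $d/(4n)$, with overwhelming probability. By (\ref{ImG}), the $D\times D$ block of $\im G$ then has $J$ eigenvalues that are at least $d/(8n\eta)$.

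Now $\hat G=G-Gvv^*G/\langle v,Gv\rangle$, so $\im\hat G-\im G$ has rank at most $2$. Hence, with overwhelming probability, the $D\times D$ block of the nonnegative matrix $\im\hat G$ has $J-2$ eigenvalues that are at least $d/(8n\eta)$. This block is independent of $b$. A sum of $J-2$ independent standard exponential variables exceeds $1$ with overwhelming probability, so we get
\[
\langle b,(\im\hat G)b\rangle\ge\frac{sd}{8n\eta}.
\]
Inserting this into (\ref{overlap}) gives the bound $C\eta^2/d=CN^{4\epsilon}\omega_i/d$.
\end{proof}

For the remaining proofs let $n\in\cN_s$, and write $\E_{n-1}$ for the conditional expectation given $A_{n-1}$. By (\ref{schur}) and (\ref{S}),
\begin{equation}\label{innov}
Y=q-e-\delta,\qquad S=-m'+\tilde\delta,
\end{equation}
where
\[
\delta=\frac{A_{nn}}s-\sum_i(g_i-1)f_i,\qquad\tilde\delta=\sum_i(g_i-1)f_i^2.
\]
Given $A_{n-1}$, these are sums of independent centered variables. By (\ref{sums}),
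\begin{equation}\label{deltas}
\delta\prec\ell^{-1/2},\qquad\tilde\delta\prec\ell^{-3/2},\qquad\E_{n-1}\delta^3=-2\sum_if_i^3\prec\ell^{-2}.
\end{equation}
Put $\lambda=e+\delta$, so that $\lambda\prec\ell^{-1/2}$ and $\theta=1+\lambda/(2q)$. Note that $|q|$ and $|\bar m|$ are of order $1$.

\begin{proof}[Proof of Lemma \ref{LemV}]
Let $Q$ be the linear map from $(v_i)$ to $V^{(n)}$ defined by (\ref{V}), and let $Q_i$ be its $i$th column. It is a function of $A_{n-1}$. On each level $k$, the entries of $Q_i$ are nonnegative with sum at most $1$. Lemma \ref{LemOverlap}, applied to level $n-1$, therefore gives
\begin{equation}\label{column}
|Q_i|^2\le\sum_{k=1}^{n-1}\max_j|\langle u^{n-1}_i,u^k_j\rangle|^2\prec\omega_i\sum_{k=1}^{n-1}\frac1{n-k}\prec\omega_i.
\end{equation}
We have $v_i=f_i(1-g_i)-\frac\lambda{2q}f_ig_i$. For the first part, independence of the $g_i$ together with (\ref{sums}) and (\ref{column}) gives
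\[
\E_{n-1}\Big|\sum_if_i(1-g_i)Q_i\Big|^2=\sum_i|f_i|^2|Q_i|^2\prec\ell^{-1}.
\]
For the second part, $\sum_i|f_i|g_i|Q_i|\prec1$ by the same two estimates, and $\lambda\prec\ell^{-1/2}$. Hence $\|V^{(n)}\|\prec\ell^{-1/2}$.

Next, $\E_{n-1}v_i=-f_i(e-f_i)/(2q)$, and $e-f_i\prec\ell^{-1}$. The triangle inequality gives $\|\E_{n-1}V^{(n)}\|\prec\ell^{-1}$. Since $V^{(n)}$ is a function of $A_n$, the vectors $V^{(n)}-\E_{n-1}V^{(n)}$ are orthogonal for different $n$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LemLin}]
We have already proved (\ref{fbounds}). Write $\rho=n/s=\bar mq$, and let ``const'' stand for a deterministic number. With overwhelming probability $|\lambda|\le|q|/2$, so Taylor expansions in $\lambda/q$ are allowed. By (\ref{innov}),
\begin{equation}\label{mY}
mY-\rho=-\bar m\lambda+qe-e\lambda.
\end{equation}
From (\ref{K}), (\ref{locallaw}), (\ref{deltas}) and (\ref{mY}) we get
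\[
K_n=\text{const}+\bar m\delta+O_\prec(\ell^{-1}),\qquad\log Y_n=\text{const}-\frac\delta q+O_\prec(\ell^{-1}).
\]
The variables $\delta$ for different $n$ are martingale differences, and (\ref{Kbound}) follows.

To prove (\ref{Rbound}), we use (\ref{K}), (\ref{R}) and (\ref{S}) to write
\[
R_n=\frac12(m_n'+m')-\frac1s+\Psi_1+\Psi_2+\Psi_3,
\]
where
\begin{align*}
\Psi_1&=\zeta m-\frac12m^2-mY+\rho\log Y,\\
\Psi_2&=-\frac\lambda{2q}\Big(mY-\rho+\frac1s\Big),\\
\Psi_3&=\frac{\zeta(S+1/s)}Y-\frac{YS}{2q}.
\end{align*}
Since $Y=\zeta-m-\delta$, we have $\Psi_1=\frac12m^2+m\delta+\rho\log(q-\lambda)$. Its terms of first order in $e$ and $\delta$ cancel, because $\bar m=\rho/q$. We are left with
\[
\Psi_1=\text{const}+e\delta-\frac{\rho\lambda^2}{2q^2}-\frac{\rho\delta^3}{3q^3}+O_\prec(\ell^{-2}).
\]
By (\ref{mY}),
\[
\Psi_2=\frac{\rho\lambda^2}{2q^2}-\frac{e\delta}2-\frac\delta{2qs}+O_\prec(\ell^{-2}).
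\]
So the terms in $\lambda^2$ cancel as well; this is the reason for our choice of $\theta$. Finally, $S=\bar S+\tilde\delta+O_\prec(\ell^{-2})$ with $\bar S=O(1/N)$. Hence
\[
\Psi_3=\text{const}+\frac{a_1\delta}N+a_2\tilde\delta+O_\prec(\ell^{-2}),
\]
where $a_1$ and $a_2$ are bounded and deterministic.

Adding these expansions and using (\ref{locallaw}) and (\ref{deltas}), we obtain
\[
R_n=\text{const}+D_n+O_\prec(\ell^{-2}),
\]
where $D_n$ is a linear combination of $e\delta$, $\delta/N$, $\tilde\delta$ and $\delta^3-\E_{n-1}\delta^3$ with bounded deterministic coefficients. The $D_n$ are martingale differences, and $D_n\prec\ell^{-3/2}$. This proves (\ref{Rbound}).
\end{proof}

\section{Relation to the matrix dynamics and to the edge}\label{secrelation}

Random matrices entered the proof only at fixed times. The eigenvalues of the corners of a Hermitian Brownian motion form another evolving interlacing array, which has the same correlations as Warren's process along space-like paths, \cite{FeFr}. Its fluctuations were found by Borodin \cite{Bo2}. For $n\le N$ and $t\le T$, the limiting correlation of $\xi_k(n,t)$ and $\xi_k(N,T)$ in the matrix model is $(nt/NT)^{k/2}$. In Warren's process it is, by Theorem \ref{ThGFF},
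\[
\min\Big(\frac{nT}{Nt},\frac{Nt}{nT}\Big)^{k/2}.
\]
The two models are therefore different, even in the limit, in every strictly time-like direction. For instance, the limiting correlation between the centers of mass at $(n,t)$ and at $(2n,2t)$ is $1/2$ in the matrix model and $1$ in Warren's process. The latter holds although, for each fixed $n$, the center of mass is a Brownian motion in $t$.

At the edge, the two-time distribution of \cite{Jo1} and \cite{Jo2} depends on the ratio $t/T$ in a nontrivial way. There the fluctuations live on the length scale $T^{2/3}$, which is exactly the scale that relaxes in time $T$. In the bulk, Theorem \ref{ThExp} shows that all scales above $T^{1/2+\epsilon}$ are still frozen after a time of order $T$. This is why the ratio $t/T$ does not appear in (\ref{cov}).

\end{document}
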